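\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Spf{Spf}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Frob{Frob}
\renewcommand{\phi}{\varphi}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\afrak}{\mathfrak{a}}
\newcommand{\dfrak}{\mathfrak{d}}
\newcommand{\ifrak}{\mathfrak{i}}
\newcommand{\pfrak}{\mathfrak{p}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
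\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\begin{document}

\title{Algebraic families of non-ordinary modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hida families and families with complex multiplication define Zariski-closed curves in Galois deformation spaces, and these curves contain infinitely many modular points. We show that they are not the only ones. For every odd prime $p$ we construct continuum many closed curves, in deformation spaces with fixed determinant, on which non-ordinary non-CM newforms of bounded level are Zariski-dense. Hence the analogue of the Andr\'e--Oort conjecture for these spaces is false. As an example, the self-dual $2411$-adic representation attached to $\Delta$ lies in such a family over $\Z_{2411}[[T]]$.
\end{abstract}
\maketitle

\section{Introduction}

The infinite fern of Gouv\^ea and Mazur \cite{GM} shows that modular points are Zariski-dense in many deformation spaces of Galois representations; see also \cite{Boeckle}, \cite{fern} and \cite{Allen19}. This raises a problem of Andr\'e--Oort type: which proper closed subschemes contain a Zariski-dense set of modular points?

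For $\GL_2$ over $\Q$ with fixed determinant, the generic fiber of the deformation space is a surface, so the problem concerns curves. Two kinds of curves with infinitely many modular points are classical: twists of Hida families \cite{Hida} and families with complex multiplication. To our knowledge no other example has been found. Coleman \cite{Coleman97} deforms non-ordinary eigenforms of finite slope, but his families are rigid analytic, and his construction does not produce closed curves in the spectrum of the deformation ring. Emerton's survey \cite[\S2]{Emerton} discusses this contrast between algebraic and analytic families.

Related results suggest that such curves should be rare. A formal subscheme of a formal torus with a dense set of torsion points is a union of torsion translates of subgroups \cite{Serban}. Rigidity phenomena for ordinary families were found by Calegari--Mazur \cite{CalegariMazur} and by Ash--Pollack--Stevens \cite{APS}. We show that curves with infinitely many modular points are nevertheless abundant.

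Let $p$ be an odd prime and $S$ a finite set of primes containing $p$. Let $\Gcal$ be the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$, let $\Gcal_p={\rm Gal}(\bar\Q_p/\Q_p)$, and let $\chi$ be the cyclotomic character. Fix an embedding $\bar\Q\hookrightarrow\bar\Q_p$ and normalize the valuation by $v(p)=1$. A \emph{newform} will be a cuspidal newform $f$ with trivial character, of even weight $k\geq2$, whose level is divisible only by primes in $S$. We attach to it the self-dual twist $V_f=\rho_f\otimes\chi^{1-k/2}$ of its Galois representation, so that
\[\det V_f=\chi,\qquad \tr(\Frob_\ell|V_f)=\ell^{1-k/2}a_\ell(f)\quad\text{for }\ell\notin S.\]

Let $\bar\tau:\Gcal\to\Fbb_p$ be a continuous pseudo-character of dimension $2$ with determinant $\bar\chi$. Let $R$ be its universal deformation ring with determinant $\chi$, and put $X=\Spec R$. A closed point of $X[1/p]$ is \emph{modular} if it is the point $x_f$ defined by $\tr V_f$ for a newform $f$. A \emph{curve} in $X$ is an integral closed subscheme of Krull dimension $2$ which is flat over $\Z_p$. Any infinite set of modular points on a curve is Zariski-dense in it.

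\begin{defn}
A \emph{node} is a modular point $x_f$ such that
\begin{enumerate}
\item[(a)] $f$ has level prime to $p$ and coefficients in $\Z_p$,
\item[(b)] the \emph{slope} $v(a_p(f))$ is less than $(k-1)/2$, where $k$ is the weight of $f$,
\item[(c)] $V_f|_{\Gcal_p}$ is not a direct sum of two characters.
\end{enumerate}
\end{defn}

If the slope is positive, then $V_f|_{\Gcal_p}$ is absolutely irreducible, so (c) is automatic. For instance $\Delta$ defines a node for $p=3,5,7$ and $2411$. By \cite[IV, A.2.4]{Serre}, so does every elliptic curve over $\Q$ without complex multiplication that has good ordinary reduction at $p$. Thus nodes exist for every odd $p$.

\begin{theo}\label{main}
Let $Y$ be an irreducible component of $X$ containing a node of level $N$. Let $x_1,\dots,x_r\in Y$ be regular closed points of $X[1/p]$, for example the points of arbitrary non-CM newforms on $Y$. Then there are continuum many curves $Z\subset Y$ with the following properties.\\
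\noindent{\rm (i)} The curve $Z$ contains $x_1,\dots,x_r$.\\
\noindent{\rm (ii)} It contains an infinite sequence of nodes $y_n$, of level dividing $N$, whose slopes are positive and strictly increasing.\\
\noindent{\rm (iii)} The $y_n$ converge $p$-adically to a point of $Z(\Z_p)$ whose Galois representation is not trianguline at $p$.
\end{theo}

By (ii), these curves are neither nearly ordinary nor of CM type. As there are uncountably many, no countable list of special subschemes can account for the closed subschemes with dense modular points. The newforms in (i) may have any coefficient field and any level at $p$; in particular they may be supercuspidal at $p$.

We obtain the curves by perturbing a given one.

\begin{theo}\label{approx}
Let $Z_0\subset X$ be a curve which contains a node $z$ of level $N$ and is regular at $z$. Let $x_1,\dots,x_r$ be closed points of $Z_0[1/p]$ different from $z$, and let $m\geq1$. Then the irreducible component of $X$ through $z$ contains continuum many curves $Z$ which satisfy {\rm (i)--(iii)}, are isomorphic to $Z_0$ over $\Z_p$, and coincide with $Z_0$ modulo $p^m$.
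\end{theo}

\begin{cor}\label{Lambda}
Assume that $\bar\tau=\tr\bar\rho$, with $\bar\rho$ absolutely irreducible and $H^2(\Gcal,\ad^0\bar\rho)=0$, and that $X$ contains a node. Then every lift of $\bar\rho$ to $\GL_2(\Z_p)$ with determinant $\chi$ is the specialization at $T=0$ of a continuous representation
\[\rho:\Gcal\longrightarrow\GL_2(\Z_p[[T]]),\qquad\det\rho=\chi,\]
whose traces topologically generate $\Z_p[[T]]$, and which specializes to $V_f$ for infinitely many non-ordinary non-CM newforms $f$ of bounded level prime to $p$.
\end{cor}

For $\Delta$, $p=2411$ and $S=\{p\}$, the vanishing of $H^2$ is a theorem of Weston \cite{Weston}. In this case $\bar\rho|_{\Gcal_p}$ is absolutely irreducible and the image of $\bar\rho$ contains $\SL_2(\Fbb_p)$. So this deformation space has no nearly ordinary points and no CM points, yet it contains continuum many curves with infinitely many eigenforms of level one.

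We also show that the Hida family of a non-CM elliptic curve with good ordinary reduction is a $p$-adic limit of such curves (Corollary \ref{Hidacor}). Moreover, every node lies in an analytic family over a weight disc that has infinitely many classical members and is neither a Coleman family nor a CM family (Corollary \ref{disc}).

The construction rests on the observation of Gouv\^ea and Mazur that two Coleman families cross at a node. We move a curve slightly off the crossing, so that it meets the two families at two distinct points, and we arrange that both points are modular. We keep one of them fixed and repeat the process at the other. The curves converge, as in St\"ackel's classical construction of analytic functions with prescribed behavior on a countable set. The implicit function theorem allows us to carry this out with closed curves of $\Spec R$.

\begin{rem}
(i) The twist by $\chi^{1-k/2}$ matters. We do not decide whether there are non-ordinary curves finite over weight space that contain infinitely many \emph{untwisted} eigensystems of fixed level. This is the form in which the question appears in \cite{Emerton}.\\
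(ii) The proof of Lemma \ref{split} uses that the two Coleman families are defined over $\Q_p$. We prove nothing about components without a node.
\end{rem}

\section{Preliminaries}

\subsection{The deformation space at modular points}
The following lemma combines the theorem of Newton and Thorne with an argument of Kisin \cite{Kisin} and Allen \cite{Allen16}.

\begin{lem}\label{regular}
Let $x_f\in X$ be the point of a non-CM newform. Then the local ring of $X$ at $x_f$ is regular of dimension $2$. In particular $x_f$ lies on a unique irreducible component, and this component has Krull dimension $3$.
\end{lem}
\begin{proof}
The representation $V_f$ is absolutely irreducible. After a finite extension of scalars, the completed local ring at $x_f$ is therefore the universal deformation ring of $V_f$ with determinant $\chi$, see \cite[\S4]{determinants}. Put $W=\ad^0V_f$. As $V_f$ is odd, the global Euler characteristic formula gives $h^1(\Gcal,W)-h^2(\Gcal,W)=2$. So it suffices to show that $h^1(\Gcal,W)\leq2$.

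We have $H^1_f(\Q,W)=0$ by \cite[Theorem B]{NT}. Hence $H^1(\Gcal,W)$ embeds into $\bigoplus_{\ell\in S}H^1(\Q_\ell,W)/H^1_f(\Q_\ell,W)$. The summand at $\ell$ has dimension $h^0(\Q_\ell,W(1))$ if $\ell\neq p$, and $2+h^0(\Q_p,W(1))$ if $\ell=p$. By local-global compatibility and \cite[Lemma 1.1.3]{Allen16}, the Weil--Deligne representation of $V_f$ at any prime has no non-zero morphism to its Tate twist. Thus $h^0(\Q_\ell,W(1))=0$ for all $\ell$, as required.

The assertion on the dimension of the component follows because complete local domains are catenary.
\end{proof}

A CM form of level prime to $p$ either has $a_p=0$ or is split at $p$. Hence the lemma applies to nodes.

A presentation $R=\Z_p[[X_1,\dots,X_n]]/\ifrak$ identifies $X(\Z_p)$ with a closed subset of $(p\Z_p)^n$. Near a node $z$ this subset is a $p$-adic analytic manifold of dimension $2$, by Lemma \ref{regular}. A \emph{chart at $z$} will be an analytic open embedding $(s,t):U\to\Z_p\times\Q_p$ of a neighborhood $U$ of $z$ in this manifold.

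The universal pseudo-character $\tau$ is odd, and it is absolutely irreducible at $z$. By Wiles's construction \cite[\S2.2]{Wiles}, it is the trace of a continuous representation over a smooth affinoid neighborhood $\Ucal$ of $z$ in the rigid generic fiber of $\Spf R$. We write $V_x$ for its fiber at $x$. The Sen polynomial of $V_x|_{\Gcal_p}$ depends analytically on $x$, see \cite{Sen} and \cite{BergerColmez}. Let $\dfrak$ be its discriminant. If $x_f\in\Ucal$ has weight $k$, then
\begin{equation}\label{Sen}
\dfrak(x_f)=(k-1)^2.
\end{equation}

\subsection{The two arcs through a node}
We use the following facts about the cuspidal eigencurve of tame level $N$, constructed in \cite{ColemanMazur} and \cite{Buzzard}.
\begin{enumerate}
\item[(a)] It is defined over $\Q_p$, and it carries a continuous pseudo-character whose value at $\Frob_\ell$ is $T_\ell$.
\item[(b)] A point of integral weight $k\geq2$ and slope less than $k-1$ is classical \cite{Coleman96}.
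\item[(c)] Let $f$ be a newform of level $N$ and weight $k$ whose Hecke polynomial at $p$ has distinct roots, and let $\lambda$ be one of the roots. If $v(\lambda)<k-1$, or if $\rho_f|_{\Gcal_p}$ is not split, then the weight map is \'etale at the point $(f,\lambda)$. See \cite{Coleman97}, \cite[\S2]{Bellaiche} and \cite{BreuilEmerton}.
\end{enumerate}

\begin{prop}\label{arcs}
Let $z$ be a node of level $N$, weight $k$ and slope $\sigma$. For every sufficiently large $\mu$, and with $M=2(p-1)p^\mu$, there are analytic maps $\gamma_-,\gamma_+:\Z_p\to X(\Z_p)$ with the following properties.\\
\noindent{\rm (i)} We have $\gamma_\pm(0)=z$ and $\dfrak(\gamma_\pm(u))=(k-1+Mu)^2$. In particular $\gamma_\pm'(0)\neq0$.\\
\noindent{\rm (ii)} For each integer $a\geq1$, the points $\gamma_-(a)$ and $\gamma_+(a)$ come from newforms of level dividing $N$ and weight $k+Ma$, of slope $\sigma$ and $k-1-\sigma$ respectively. The point $\gamma_+(a)$ is a node, and so is $\gamma_-(a)$ if $\sigma>0$.\\
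\noindent{\rm (iii)} For each integer $a\geq1$ we have $\gamma_-(a)\notin\gamma_+(\Z_p)$.
\end{prop}
\begin{proof}
Write $z=x_f$. The roots $\lambda_-$, $\lambda_+$ of the Hecke polynomial of $f$ at $p$ have valuations $\sigma<k-1-\sigma$, so both lie in $\Z_p$. They define two $\Q_p$-points of the eigencurve, and the weight map is \'etale at both.

For large $\mu$ the weight map therefore has sections through these points, defined over $\Q_p$, on the disc of weights $k+Mu$ with $|u|\leq1$. We may assume that the slope is constant on each section. The tame character is constant, hence trivial.

Twist the two resulting pseudo-characters by $\chi^{1-k/2}(\chi^{-M/2})^u$. This gives two deformations of $\bar\tau$ with determinant $\chi$ and values in $\Z_p\langle u\rangle\subset\Z_p[[u]]$, hence two homomorphisms $R\to\Z_p[[u]]$. After increasing $\mu$ they take values in $\Z_p\langle u\rangle$ and define $\gamma_\pm$. We increase $\mu$ further so that $\gamma_\pm(\Z_p)\subset\Ucal$, $M>k$ and $v(M)>v(k-1)$.

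Let $a\geq1$ and $k'=k+Ma$. Both slopes are at most $k-1$, and $k-1<(k'-2)/2$. So the two points of weight $k'$ are classical and old at $p$. Let $\lambda\in\Z_p$ be the $U_p$-eigenvalue at one of them. The associated newform has level dividing $N$ and $a_p=\lambda+p^{k'-1}/\lambda$, so its slope is $v(\lambda)$. Almost all of its Hecke eigenvalues lie in $\Z_p$, hence all of them do. This proves (ii).

By (\ref{Sen}), the formula in (i) holds when $u$ is a positive integer. By continuity it holds on $\Z_p$. Its derivative at $0$ is $2M(k-1)\neq0$, which proves (i).

Finally, suppose that $\gamma_-(a)=\gamma_+(u)$. Then $k-1+Ma=\pm(k-1+Mu)$. The minus sign is impossible because $v(M)>v(k-1)$, so $u=a$. But $\gamma_-(a)$ and $\gamma_+(a)$ come from newforms of the same weight and different slopes, so they are distinct points. This proves (iii).
\end{proof}

\subsection{The trianguline locus}
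Let $\Tcal$ be the rigid space of continuous characters of $\Q_p^\times$. For a finite extension $E$ of $\Q_p$ and $\delta\in\Tcal(E)$, let $\Rcal_E(\delta)$ be the associated $(\phi,\Gamma)$-module of rank one over the Robba ring. For $x\in\Ucal(\Q_p)$ put $D_x={\bf D}^\dagger_{\rm rig}(V_x|_{\Gcal_p})$. We call $x$ \emph{trianguline} if $\Hom(\Rcal_E(\delta),D_x\otimes E)\neq0$ for some $E$ and $\delta$.

The next lemma uses the fact that this condition becomes Zariski-closed when $\delta$ is recorded along with $x$. For non-split triangulations with regular parameters this goes back to Hellmann \cite[\S3]{Hellmann}. We derive the form we need from \cite{KPX}.

\begin{lem}\label{closed}
There are closed subsets $F_1\subset F_2\subset\cdots$ of $\Ucal(\Q_p)$ whose union is the set of trianguline points, such that $F_n$ contains no node of slope $\geq n$.
\end{lem}
\begin{proof}
The cohomology of a family of $(\phi,\Gamma)$-modules over an affinoid is computed by a complex of finite projective modules in degrees $0,1,2$, compatibly with base change \cite[\S4.4]{KPX}. Hence the set of $(x,\delta)\in\Ucal\times\Tcal$ with $H^0(D_x(\delta^{-1}))\neq0$ is Zariski-closed.

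Choose finite extensions $E_1\subset E_2\subset\cdots$ of $\Q_p$ with union $\bar\Q_p$. The set $K_n$ of all $\delta\in\Tcal(E_n)$ with $|v(\delta(p))|\leq n-1$ is compact. Therefore
\[F_n=\{x\in\Ucal(\Q_p)\mid H^0(D_x(\delta^{-1}))\neq0\ \text{for some}\ \delta\in K_n\}\]
is closed. The union of the $F_n$ is the set of trianguline points.

Let $x_f$ be a node of weight $k$ and slope $\sigma\geq1$. Twisting by a power of $\chi$ does not change $\delta(p)$, so we may replace $V_f$ by $\rho_f^\vee$. The filtered $\phi$-module of $\rho_f^\vee$ has filtration jumps $0$ and $k-1$, and eigenvalues $\lambda_\pm$ with $\sigma\leq v(\lambda_\pm)<k-1$. By weak admissibility, the induced filtration on each eigenline has its jump at $0$. By \cite[Proposition 2.4.1]{BellaicheChenevier}, the saturated submodules of rank one therefore have parameters $\delta$ with $\delta(p)=\lambda_\pm$.

Every submodule of rank one is obtained from its saturation by multiplying by a power of Fontaine's element $t$, and this multiplies $\delta(p)$ by a non-negative power of $p$. Thus $v(\delta(p))\geq\sigma$ in all cases, and $x_f\notin F_n$ for $n\leq\sigma$.
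\end{proof}

\section{Construction of the analytic curve}

Fix a node $z_0$ of level $N$ and weight $k_0$, and a chart $(s,t):U\to\Z_p\times\Q_p$ at $z_0$. For $P\in\Z_p\langle s\rangle$ we write
\[C(P)=\{y\in U\mid t(y)=P(s(y))\}\]
for its graph. The aim of this section is the following statement.

\begin{theo}\label{graph}
Let $P_0,Q_0\in\Z_p[s]$ satisfy $z_0\in C(P_0)$ and $Q_0(s(z_0))\neq0$, and let $\mu\geq0$. Then there are $P\in P_0+Q_0\Z_p\langle s\rangle$ and a sequence of nodes $y_n\in C(P)$ with the following properties.\\
\noindent{\rm (i)} Their levels divide $N$, and their weights are congruent to $k_0$ modulo $2(p-1)p^\mu$.\\
\noindent{\rm (ii)} Their slopes are positive and strictly increasing.\\
\noindent{\rm (iii)} They converge to a point of $C(P)$ which is not trianguline.
\end{theo}

\subsection{Splitting a node}
We first show how to trade one node on a graph for two modular points.

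\begin{lem}\label{split}
Let $z\in U$ be a node, with arcs $\gamma_\pm$ as in Proposition $\ref{arcs}$. Let $P,Q\in\Z_p[s]$ satisfy $z\in C(P)$ and $Q(s(z))\neq0$. Let $W\subset U$ be an open neighborhood of $z$, and let $j\geq1$. Then there are a polynomial $\tilde P\in P+p^jQ\,\Z_p[s]$ and integers $a,b\geq1$ such that the points $y=\gamma_-(a)$ and $\tilde z=\gamma_+(b)$ lie in $W\cap C(\tilde P)$, and such that $\tilde Q=(s-s(y))Q$ does not vanish at $s(\tilde z)$.
\end{lem}
\begin{proof}
We begin by making the graph transverse to $\gamma_+$. Let $(\dot s,\dot t)\neq(0,0)$ be the coordinates of $\gamma_+'(0)$. If we replace $P$ by $P+c_0(s-s(z))Q$, the derivative of $t-P(s)$ along $\gamma_+$ at $0$ becomes
\[\dot t-P'(s(z))\,\dot s-c_0\,Q(s(z))\,\dot s.\]
This vanishes for at most one value of $c_0$. After such a replacement with $c_0\in p^j\Z_p$, we may assume that the derivative is non-zero.

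Shrink $W$ so that $Q(s)$ has no zero on $W$ and the function
\[h=\frac{t-P(s)}{Q(s)}\]
maps $W$ into $p^j\Z_p$. The function $h\circ\gamma_+$ is $\Q_p$-valued and analytic near $0\in\Z_p$, and it has a simple zero at $0$. By the inverse function theorem, $h(W\cap\gamma_+(\Z_p))$ contains a neighborhood of $0$ in $\Q_p$.

Choose an integer $a\geq1$ so close to $0$ in $\Z_p$ that $y=\gamma_-(a)$ lies in $W$ and $c_1=h(y)$ lies in this neighborhood. Then there is $u\in\Z_p$ such that $z'=\gamma_+(u)$ lies in $W$ and $h(z')=c_1$. Both $y$ and $z'$ lie on the graph of $P+c_1Q$. They are distinct by Proposition \ref{arcs} (iii), so $s(y)\neq s(z')$.

The point $z'$ need not be modular, and we correct this last. The function
\[\tilde h=\frac{t-P(s)-c_1Q(s)}{\tilde Q(s)}\]
is defined and continuous near $z'$, and it vanishes at $z'$. Choose an integer $b\geq1$ so close to $u$ that $\tilde z=\gamma_+(b)$ lies in $W$, that $\tilde Q(s(\tilde z))\neq0$, and that $c_2=\tilde h(\tilde z)$ lies in $p^j\Z_p$. Then $\tilde P=P+c_1Q+c_2\tilde Q$ has the required properties.
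\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem $\ref{graph}$]
Let $\Ucal$ be the affinoid neighborhood of $z_0$ chosen in Section 2, and let $F_n$ be as in Lemma \ref{closed}. Choose a compact open neighborhood $W_0$ of $z_0$ in $U\cap\Ucal(\Q_p)$. We construct inductively polynomials $P_n,Q_n\in\Z_p[s]$, nodes $z_n\in C(P_n)$ with $Q_n(s(z_n))\neq0$, and compact open neighborhoods $W_n$ of $z_n$. Write $k_n$ and $\sigma_n$ for the weight and the slope of $z_n$.

Given these objects for $n$, choose arcs through $z_n$ with $M$ divisible by $2(p-1)p^\mu$. Apply Lemma \ref{split} to $z_n$, $P_n$, $Q_n$, $W_n$ and $j=n+1$. We obtain points $y_{n+1},z_{n+1}\in W_n\cap C(P_{n+1})$, where
\begin{equation}\label{step}
P_{n+1}-P_n\in p^{n+1}Q_n\Z_p[s],\qquad Q_{n+1}=(s-s(y_{n+1}))Q_n.
\end{equation}
By Proposition \ref{arcs}, the point $y_{n+1}$ is modular of slope $\sigma_n$, and $z_{n+1}$ is a node of slope
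\[\sigma_{n+1}=k_n-1-\sigma_n>\sigma_n.\]
Slopes of nodes are non-negative integers, so $\sigma_{n+1}\geq n+1$. Hence $z_{n+1}\notin F_{n+1}$. We let $W_{n+1}\subset W_n$ be a compact open neighborhood of $z_{n+1}$ which has diameter at most $p^{-n-1}$ and is disjoint from $F_{n+1}$. This completes the induction.

By (\ref{step}), the $P_n$ converge to some $P\in\Z_p\langle s\rangle$, and $P-P_n\in Q_n\Z_p\langle s\rangle$ for all $n\geq0$. For $n\geq1$ we have $y_n\in C(P_n)$ and $Q_n(s(y_n))=0$, so $y_n\in C(P)$.

The intersection of the $W_n$ is a single point $y_\infty$. It is the limit of the $y_n$, so it lies on $C(P)$. It lies in none of the $F_n$, so it is not trianguline. Finally we discard $y_1$, which may have slope $0$. The remaining $y_n$ are nodes and satisfy (i) and (ii), by Proposition \ref{arcs} (ii).
\end{proof}

\section{The algebraic construction}

\subsection{Deformations of a curve}
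In a suitable chart, every graph $C(P)$ lies on a closed curve of $X$. The proof uses the familiar device behind Tougeron's implicit function theorem: one perturbs by multiples of the square of a Jacobian determinant.

\begin{prop}\label{deform}
Let $Z_0=\Spec I$, $z$, $x_1,\dots,x_r$ and $m$ be as in Theorem $\ref{approx}$, and let $\pi:R\to I$ be the quotient map. There are a chart $(s,t):U\to\Z_p\times\Q_p$ at $z$, with $s\in R$ and $s(z)=t(z)=0$, and surjections $\pi_P:R\to I$ for $P\in\Z_p\langle s\rangle$, with the following properties.\\
\noindent{\rm (i)} We have $\pi_P\equiv\pi$ modulo $p^m$, and $\pi_P(s)=\pi(s)\notin\Z_p$.\\
\noindent{\rm (ii)} The curve $Z_P=V(\ker\pi_P)$ contains $x_1,\dots,x_r$.\\
\noindent{\rm (iii)} We have $C(P)\subset Z_P(\Z_p)$, and $s$ maps $C(P)$ onto $s(U)$.
\end{prop}
\begin{proof}
Write $R=\Z_p[[X_1,\dots,X_n]]/\ifrak$ with $X_i(z)=0$, and put $c_i=\pi(X_i)$. Both $I$ and $R$ are regular at $z$. After renumbering, we may assume that $c_1$ is a uniformizer of the local ring of $I$ at $z$, and that $X_1,X_2$ is a regular system of parameters of $R$ at $z$. Then there are $\Phi_3,\dots,\Phi_n\in\ifrak$ and a power series $g$ such that
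\[g(z)\neq0,\qquad g\,\ifrak\subset(\Phi_3,\dots,\Phi_n),\qquad\det\big(\partial\Phi_i/\partial X_j\big)_{i,j\geq3}(z)\neq0.\]
Let $J$ be this Jacobian matrix evaluated at $c=(c_1,\dots,c_n)$. Let $J^\ast$ be its adjugate and $d=\det J\in I$; if $n=2$ we put $d=1$. Choose $a\in I$ which vanishes at $x_1,\dots,x_r$ but not at $z$.

Choose $e\geq1$ such that $(X_1,X_2)$ is a chart on $U'=X(\Z_p)\cap(p^e\Z_p)^n$. We may increase $m$, so we assume that $m\geq e$ and $m>v(g(z))$.

Given $P$, put $b=p^maP(c_1)\in I$. We look for a zero of $\Phi=(\Phi_3,\dots,\Phi_n)$ of the form
\[c'=(c_1,\ c_2+d^2b,\ c_3+dbw_3,\ \dots,\ c_n+dbw_n),\qquad w=(w_j)\in I^{n-2}.\]
We have $\Phi(c)=0$ and $JJ^\ast=d$. So Taylor expansion gives
\begin{align*}
\Phi(c')&=d^2b\,\partial_2\Phi(c)+db\,Jw+d^2b^2H(w)\\
&=db\,J\Big(w+J^\ast\big(\partial_2\Phi(c)+bH(w)\big)\Big).
\end{align*}
Here $H$ is a tuple of power series in $w$ whose coefficients lie in $I$ and tend to $0$ $p$-adically. Since $b\in pI$, the map $w\mapsto-J^\ast(\partial_2\Phi(c)+bH(w))$ is a contraction of the $p$-adically complete module $I^{n-2}$. Its fixed point gives $c'$ with $\Phi(c')=0$.

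As $g(c')\equiv g(c)$ modulo $p^m$, the element $g(c')$ does not vanish at $z$. Since $I$ is a domain, every element of $\ifrak$ vanishes at $c'$. Hence $X_i\mapsto c_i'$ defines a homomorphism $\pi_P:R\to I$, and $\pi_P\equiv\pi$ modulo $bI$. It is surjective because it is surjective modulo $p$. Assertions (i) and (ii) follow from $b\in p^maI$ and the choice of $c_1$.

Near $z$, the set $Z_0(\Z_p)$ is a manifold of dimension $1$ with coordinate $X_1$. So there are a disc $D\subset\Z_p$ around $0$ and an analytic map $\xi:D\to Z_0(\Z_p)\cap U'$ with $X_1(\xi(s))=s$, such that $da$ has no zero on $\xi(D)$. On $U=\{y\in U'\mid X_1(y)\in D\}$ we define the chart
\[s=X_1,\qquad t=\frac{X_2-c_2(\xi(s))}{(p^md^2a)(\xi(s))}.\]
Let $s_1\in D$, and view $\xi(s_1)$ as a homomorphism $I\to\Z_p$. The point $\xi(s_1)\circ\pi_P$ of $Z_P(\Z_p)$ is congruent to $\xi(s_1)\circ\pi$ modulo $p^m$, and its first coordinate is $s_1$. So it lies in $U$. By the formula for $c_2'$, its coordinates in our chart are $(s_1,P(s_1))$. As the chart is injective, these points are exactly the points of $C(P)$. This proves (iii).
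\end{proof}

\begin{proof}[Proof of Theorem $\ref{approx}$]
Take the chart of Proposition \ref{deform}. By Lemma \ref{regular} we may choose $e$ in its proof so large that $U$ meets only one irreducible component $Y$ of $X$. Each $Z_P$ is irreducible and meets $U$, so $Z_P\subset Y$.

Fix $s_\ast\in s(U)$ with $s_\ast\neq0$. For $\lambda\in\Z_p$ apply Theorem \ref{graph} with $z_0=z$, $P_0=\lambda s$ and $Q_0=s-s_\ast$. Let $P$ be the resulting power series, and put $Z(\lambda)=Z_P$. By Proposition \ref{deform}, this curve has all the required properties.

It remains to count these curves. The curve $Z(\lambda)$ contains the point of $U$ with coordinates $(s_\ast,\lambda s_\ast)$. On any one of the curves, the function $s-s_\ast$ is non-zero, so it vanishes at only finitely many $\Z_p$-points. Hence the map $\lambda\mapsto Z(\lambda)$ has finite fibers.
\end{proof}

\subsection{Curves through given points}
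To deduce Theorem \ref{main} we need a curve to start from. We use two results of local algebra.

The first is the local Bertini theorem of Flenner \cite{Flenner} and Trivedi \cite{Trivedi}; see also \cite[Theorem 1.1]{OchiaiShimomoto}. Let $\afrak$ be a proper ideal of a noetherian local ring, and fix finitely many primes not containing $\afrak$. Then some $a\in\afrak$ lies in none of these primes and satisfies $a\notin\pfrak^{(2)}$ for all primes $\pfrak\not\supset\afrak$.

The second is Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}. If $A$ is a complete noetherian local domain of dimension $3$ and $h\in A$ is a non-unit, then the punctured spectrum of $A/hA$ is connected.

\begin{lem}\label{Bertini}
Let $A\supset\Z_p$ be a complete noetherian local domain of dimension $3$ with finite residue field of characteristic $p$. Let $x_0,\dots,x_r$ be regular closed points of $\Spec A[1/p]$. Then $\Spec A$ has an integral closed subscheme of dimension $2$ which contains these points and is regular at them.
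\end{lem}
\begin{proof}
The normalization of $A$ is finite over $A$, is local, and agrees with $A$ near the $x_i$. So we may assume that $A$ is normal. Its punctured spectrum $B$ then has only finitely many singular points.

Let $\afrak$ be the ideal of $\{x_0,\dots,x_r\}$. Choose $a\in\afrak$ as in the local Bertini theorem, avoiding the singular points of $B$ and the minimal primes of $pA$. By the Chinese remainder theorem in $A[1/p]$, there is $b\in\afrak$ which vanishes to order exactly one at each $x_i$. After adding a suitable element of $\afrak^2$, we may assume that $b$ lies in no minimal prime of $aA$. Then $V(a,b)\cap B$ is finite.

Put $h=a+\lambda b$ with $\lambda\in p^2\Z_p$. We claim that $V(h)\cap B$ is regular for all but finitely many $\lambda$. Excluding finitely many $\lambda$, we may assume that $V(h)$ avoids the singular points of $B$. We then have to show that $h\notin\pfrak^{(2)}$ for every closed point $\pfrak$ of $V(h)\cap B$. There are three cases.

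If $p\in\pfrak$, then $\pfrak\not\supset\afrak$ and $h\equiv a$ modulo $\pfrak^2$. Hence $h\notin\pfrak^{(2)}$.

If $p\notin\pfrak$ and $b\in\pfrak$, then $\pfrak$ lies in the finite set $V(a,b)\cap B$. At each such point at least one of $a$ and $b$ lies outside $\pfrak^{(2)}$, so at most one value of $\lambda$ has to be excluded.

If $pb\notin\pfrak$ and $h\in\pfrak^{(2)}$, then the continuous differential $d(a/b)$ vanishes at $\pfrak$, and $a/b$ takes the value $-\lambda$ there. The zero locus of $d(a/b)$ on the regular part of $\Spec A[1/pb]$ has finitely many irreducible components. The function field of each component is finite over the fraction field of some $\Z_p[[T_1,\dots,T_j]]$. In this field $a/b$ is killed by all $\partial/\partial T_i$, so it is algebraic over $\Q_p$. Thus $a/b$ takes only finitely many values on the zero locus, and again only finitely many $\lambda$ are excluded. This proves the claim.

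For $\lambda$ as in the claim, $V(h)\cap B$ is regular and connected, hence integral. Its closure is the required subscheme.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
The given node lies on no component other than $Y$, by Lemma \ref{regular}. By Proposition \ref{arcs} it is a limit of other nodes of level dividing $N$. So $Y$ contains such a node $z$ different from $x_1,\dots,x_r$. Since $\dim Y=3$, Lemma \ref{Bertini} gives a curve $Z_0\subset Y$ through $z,x_1,\dots,x_r$ which is regular at $z$. Now apply Theorem \ref{approx}. The points of non-CM newforms are regular by Lemma \ref{regular}.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{Lambda}$]
Here $R$ is the universal deformation ring of $\bar\rho$ with determinant $\chi$. It is topologically generated by traces, and $R\cong\Z_p[[X_1,X_2]]$. Choose the coordinates so that the given lift $x$ is the origin, and choose a node $z\neq x$. After exchanging the coordinates if necessary, we have $X_2(z)=\lambda X_1(z)$ with $\lambda\in\Z_p$.

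Apply Theorem \ref{approx} to $Z_0=V(X_2-\lambda X_1)$ and $x_1=x$. We obtain a surjection $R\to\Z_p[[T]]$ through which $x$ and infinitely many nodes of positive slope and bounded level factor. After a translation of $T$, the point $x$ is given by $T=0$. Let $\rho$ be the pushforward of the universal deformation.
\end{proof}

\subsection{Comparison with Hida and Coleman families}
Let $f$ be the newform of an elliptic curve over $\Q$ without complex multiplication and with good ordinary reduction at $p$. Let $\mathbb I$ be the irreducible component through $f$ of Hida's ordinary Hecke algebra, generated over the Iwasawa algebra $\Lambda$ by $U_p$ and the $T_\ell$ with $\ell\notin S$. It is finite over $\Lambda$ and \'etale over $\Lambda$ at $f$, see \cite{Hida}. Take for $\bar\tau$ the reduction of $\tr V_f$. As $p$ is odd, the self-dual twist of the pseudo-character over $\mathbb I$ is defined, and it gives a homomorphism $R\to\mathbb I$. Let $Z_f\subset X$ be the closed subscheme defined by its kernel.

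\begin{cor}\label{Hidacor}
For every $m\geq1$ there are continuum many curves which coincide with $Z_f$ modulo $p^m$ and satisfy {\rm (ii)} and {\rm (iii)} of Theorem $\ref{main}$.
\end{cor}
\begin{proof}
By Theorem \ref{approx} it suffices to show that $Z_f$ is a curve which is regular at the node $x_f$. Let $\psi:\Gcal_p\to\mathbb I^\times$ be the character of the ordinary line of the twisted family. Its values on inertia topologically generate $\Lambda$, and they satisfy $\psi^2-\tau\psi+\chi=0$. Hence $\mathbb I$ is finite over $R$, and $Z_f$ is a curve.

A closed point of $\Spec\mathbb I[1/p]$ is determined by its image in $X$ and the specialization of $\psi$. As $V_f$ has only one $\Gcal_p$-stable line, $x_f$ has only one preimage. The map $\Spec\mathbb I\to X$ is unramified there, because $\gamma_-'(0)\neq0$. So it is a closed immersion over a neighborhood of $x_f$, and $Z_f$ is regular at $x_f$.
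\end{proof}

On a small disc of weights the twist can be removed.

\begin{cor}\label{disc}
Let $x_f$ be a node of level $N$ and weight $k$. Then there are $\mu\geq1$ and power series $a_\ell(s)\in\Z_p\langle s\rangle$ for $\ell\notin S$, with $a_\ell(0)=a_\ell(f)$, which have the following property. For infinitely many integers $s_n$, the values $a_\ell(s_n)$ are the Hecke eigenvalues of a non-CM newform $f_n$ of level dividing $N$ and weight $k+p^\mu s_n$. The slopes of the $f_n$ are finite and tend to infinity.
\end{cor}
\begin{proof}
Near $x_f$ put $\kappa=1+\sqrt{\dfrak}$, with the square root chosen so that $\kappa(x_f)=k$. By Proposition \ref{arcs} we have $\kappa(\gamma_+(u))=k+Mu$ for small $u$. So $\kappa-k$ is part of a system of local coordinates $(\kappa-k,t_0)$ at $x_f$ with $t_0\circ\gamma_+=0$.

Choose $\mu>v(k-1)$ so large that $(s,t)=p^{-\mu}(\kappa-k,t_0)$ is a chart onto $\Z_p^2$ whose inverse is given by a homomorphism $R\to\Z_p\langle s,t\rangle$. Let $z_0=\gamma_+(a)$, with $a\geq1$, be a node in this chart. Apply Theorem \ref{graph} with $P_0=0$ and $Q_0=s$. The resulting series satisfies $P(0)=0$.

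The weights $k_n$ of the nodes $y_n$ are congruent to $k$ modulo $2(p-1)p^\mu$. Together with (\ref{Sen}) and $\mu>v(k-1)$, this gives $\kappa(y_n)=k_n$. Hence $s_n=s(y_n)=(k_n-k)/p^\mu$ is an integer. Let $\langle\ell\rangle$ be the projection of $\ell$ to $1+p\Z_p$. Then the series
\[a_\ell(s)=\ell^{k/2-1}\,\langle\ell\rangle^{p^\mu s/2}\cdot\tau(\Frob_\ell)(s,P(s))\]
have the required properties.
\end{proof}

\end{document}
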